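\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\dd}{\mathsf d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Anomalous diffusion in the correlated-in-time Kraichnan model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove anomalous diffusion for the standard correlated-in-time version of the Kraichnan model. The velocity is the stationary, divergence-free Gaussian field on $\T^d$, $d\ge2$, whose Fourier modes are independent Ornstein--Uhlenbeck processes with variance proportional to $|k|^{-d-2\alpha}$ and correlation time proportional to $|k|^{-z}$. Whenever $2\alpha+\max(z,1)<2$, the norm of the solution operator on mean-zero $L^2$ data decays exponentially in mean square, uniformly in the diffusivity. This range contains the Kolmogorov exponents as well as fields with a single correlation time, and the correlation time need not be small. For $z>2\alpha$ the estimate is also uniform in the white-in-time limit.
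\end{abstract}

\section{Introduction}

We study a passive scalar on the torus $\T^d$, $d\ge 2$, solving
\begin{equation}\label{eq.ad}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta,
\end{equation}
where $u$ is the centered Gaussian field with covariance
\begin{equation}\label{eq.cov}
\E\,u(t,x)\otimes u(s,y)=\frac1\epsilon\sum_{k\in\Z^d\setminus\{0\}}\frac{e^{-|k|^z|t-s|/\epsilon}}{|k|^{d+2\alpha}}\Big(I-\frac{k\otimes k}{|k|^2}\Big)e^{ik\cdot(x-y)}.
\end{equation}
Here $\alpha>0$ sets the spatial regularity, $\epsilon>0$ is the correlation time of the largest scales, and $z\ge0$ determines how much faster the small scales decorrelate. Section~\ref{s.model} sets up the model and its two-point motion. In Section~\ref{s.main} we derive exponential decay of $\theta$, uniformly in $\kappa$, from two estimates on the two-point motion. These estimates are proved in Sections~\ref{s.reg} and~\ref{s.escape}.

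\subsection{Background and motivation}

A scalar carried by a turbulent flow is expected to lose variance at a rate that does not vanish with $\kappa$. The classical random example of this \emph{anomalous diffusion} is the white-in-time Kraichnan model \cite{Kra,BGK,LJR}. For that model Rowan \cite[Theorem 1.1]{Row24} proved, for every spatial exponent in $(0,1)$ and all mean-zero data,
\begin{equation}\label{eq.rowan}
\E\|\theta_t\|_{L^2}^2\le Ce^{-t/C}\|\theta_0\|_{L^2}^2,
\end{equation}
with $C$ independent of $\kappa$. Sharp regularization estimates have since been obtained in \cite{GGM,DGP,Row25}. All of these results use the closed equation for the two-point correlation, which is lost as soon as the velocity has memory. The loss matters: \cite{Row24} also constructs correlated-in-time approximations of Kraichnan fields that have no anomalous diffusion. That paper leaves open the time-mollified Kraichnan field and the fields with scale-dependent correlation times studied by Chaves, Gaw\c edzki, Horvai, Kupiainen and Vergassola \cite{CGHKV}. The model \eqref{eq.cov} is the periodic form of the latter.

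Outside the white-in-time setting, anomalous diffusion has been proved for specially constructed fields. Deterministic examples include \cite{DEIJ,AV,HCR}. Recently Fefferman and Mayboroda \cite{FM} treated a random field with finite correlation times, built from renewed eddies whose centers are transported by the larger eddies. For sufficiently short eddy lifetimes (small Kubo number), they prove Richardson's law and the dissipation of a positive fraction of the variance in expectation. Their construction is designed to control \emph{sweeping}, the rapid passage of particles across small eddies. In \eqref{eq.cov} the small scales are not transported, and sweeping has to be confronted.

Colombo, Hess-Childs and Rowan \cite{CHR} identified two thresholds for random multiscale fields. For autonomous fields they prove uniqueness of trajectories, away from the zeros of the field, when $\alpha>1/2$. For fields refreshed in time they prove uniqueness in a range that reads $2\alpha+z>2$ in our notation. On the other side of the thresholds they construct particular ill-posed examples, with one scale active at a time. For \eqref{eq.cov} itself, Maurelli and Morlacchi \cite{MM} record that no analytical result on pair separation is available outside the range $2\alpha+z>2$. They give numerical evidence of separation for a sparse two-dimensional variant with $(\alpha,z)=(1/5,1)$.

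\subsection{Contributions of this paper}

We prove anomalous diffusion for \eqref{eq.cov} in the whole region below both thresholds. Let $S^\kappa_t:\theta_0\mapsto\theta_t$ be the random solution operator of \eqref{eq.ad} on the mean-zero subspace of $L^2(\T^d)$. We write $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm.

\begin{theorem}\label{thm.main}
Let $d\ge2$ and $\epsilon>0$, and let $\alpha>0$ and $z\ge0$ satisfy
\begin{equation}\label{eq.range}
2\alpha+\max(z,1)<2.
\end{equation}
There exists $C(d,\alpha,z,\epsilon)<\infty$ such that for all $\kappa\in(0,1]$ and $t>0$,
\begin{align}
\E\sup_{\int\theta_0=0,\ \|\theta_0\|_{L^2}=1}\|S_t^\kappa\theta_0\|_{L^2}^2&\le Ce^{-t/C},\label{eq.op}\\
\E\|S^\kappa_t\|_{\rm HS}^2&\le C(1+t^{-C})e^{-t/C}.\label{eq.hs}
\end{align}
If in addition $z>2\alpha$, then $C$ can be chosen independent of $\epsilon\in(0,1]$.
\end{theorem}

Thus \eqref{eq.rowan} holds for a velocity that is H\"older continuous in space and time. It holds with the supremum over data inside the expectation, so the data may depend on the whole velocity field. Three cases deserve mention.
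\begin{itemize}
\item As $\epsilon\to0$, \eqref{eq.cov} converges to twice the Kraichnan covariance with exponent $\alpha+z/2$. Every exponent in $(0,1)$ is reached with $z>2\alpha$ and \eqref{eq.range}. So \eqref{eq.rowan} is the formal endpoint $\epsilon=0$ of a family of estimates with a single constant.
\item For $z=0$, $u$ is a multiple of the Kraichnan field mollified in time by the kernel $\epsilon^{-1}e^{-t/\epsilon}1_{t>0}$. The theorem applies for every $\alpha<1/2$.
\item The Kolmogorov exponents $(\alpha,z)=(1/3,2/3)$ are covered for every $\epsilon$, that is, for every Kubo number.
\end{itemize}

\begin{corollary}\label{cor.main}
Under the hypotheses of Theorem~\ref{thm.main}, the following hold with $C$ independent of $\kappa\in(0,1]$.
\begin{enumerate}
\item Let $X,Y$ be particles advected by $u$, with independent molecular noises of diffusivity $\kappa$, started at any two points, possibly equal. The law of $(X_t,Y_t)$, averaged over $u$, has a density that differs from $1$ by at most $C(1+t^{-C})e^{-t/C}$.
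\item For $t\in(0,1]$ and deterministic mean-zero $\theta_0$, we have $\E\|\theta_t\|_{L^2}^2\le(1-t^C/C)\|\theta_0\|_{L^2}^2$.
\item Almost surely there exist $K<\infty$ and a sequence $\kappa_i\to0$ such that $\|S_t^{\kappa_i}\|_{L^2\to L^2}\le Ke^{-t/C}$ for all $i$ and $t$.
\end{enumerate}
\end{corollary}

The two conditions in \eqref{eq.range} match the thresholds of \cite{CHR}, but we do not prove a converse here. Our short-time exponents are not sharp. Unlike \cite{Row24}, we include no small-scale cutoff and do not track the dependence of $C$ on the exponents.

The heuristic behind \eqref{eq.range} is known \cite{TD,CHR}. An eddy of size $\ell$ has speed $\ell^\alpha$. It acts on a particle until it is refreshed or the particle is swept out of it, hence for a time $\ell^{\max(z,1)}$. If successive kicks are independent, a pair at distance $\ell$ doubles its distance in time $\ell^{2-2\alpha-\max(z,1)}$.

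Our proof keeps the outline of \cite{Row24}: an $L^2$ decay estimate and a Nash estimate for the two-point motion. Since there is no closed equation for the pair alone, we add the velocity field to the state. At $\kappa=0$ the resulting process dissipates only in the velocity variables, and this dissipation must be transferred to the positions.

Away from the diagonal $\{x=y\}$ we do so by comparing trajectories, in the spirit of H\"ormander \cite{Hor} and of trajectory proofs of kinetic Poincar\'e inequalities \cite{GM,NZ}. The use of time-integrated inequalities to obtain decay follows \cite{AAMN}, and hypocoercivity was applied to the two-point motion of a smooth flow in \cite{NS}.

The main work is near the diagonal. For $z>2\alpha$ we test against a first-order corrector, as is usual in diffusion approximation (compare \cite{FM}). For $z\le2\alpha$ the field changes too slowly for this. There we use the observation, also central in \cite{CHR}, that sweeping turns independence in space into independence in time. We extract independent eddies from $u$ and show that a pair crossing them is extremely unlikely to remain at distance $\ell$. All other scales stay present. They are handled using only incompressibility and H\"older continuity.

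\section{The Ornstein--Uhlenbeck model}\label{s.model}

We assume \eqref{eq.range} and $\kappa\in(0,1]$ throughout. The torus $\T^d=(\R/2\pi\Z)^d$ carries normalized Lebesgue measure. Constants $c,C$ depend on $d,\alpha,z$ and on an upper bound for $\epsilon$. Only in Subsections~\ref{ss.sweep} and~\ref{ss.ld}, which are not needed when $z>2\alpha$, do we let them depend on $\epsilon$ itself. We fix an exponent
\[
\frac{\alpha}{1+\alpha}<\beta<\alpha .
\]

\subsection{Specification of the random drift}

Let $(e_j)$ be the usual orthonormal basis of mean-zero divergence-free fields, of the form $\sqrt2\,n\cos(k_j\cdot x)$ and $\sqrt2\,n\sin(k_j\cdot x)$ with $n\perp k_j$. Set $\lambda_j=|k_j|^z$. Let $Z_j$ be independent stationary Ornstein--Uhlenbeck processes on $\R$ with covariance $e^{-\lambda_j|t-s|/\epsilon}$. Then
\[
u(t,\cdot)=u_t=\epsilon^{-1/2}\omega_t,\qquad \omega_t=\sum_j|k_j|^{-d/2-\alpha}Z_j(t)e_j .
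\]
Let $\mu$ be the law of $\omega_t$, and let $\partial_j$ denote differentiation in the standard Gaussian coordinate $Z_j$. Since $z\beta<2\alpha$,
\[
\E|\omega_t(x)-\omega_s(y)|^2\le C|x-y|^{2\alpha}+C(|t-s|/\epsilon)^\beta .
\]
Kolmogorov's criterion and Fernique's theorem show that $\sup_{s\le\epsilon}\|\omega_s\|_{C^\beta}$ has Gaussian tails, uniformly in $\epsilon$. For fixed $\epsilon$ the same holds for $\sup_{s\le1}\|u_s\|_{C^\beta}$ and $\|u\|_{C^{\beta/3}([0,1]\times\T^d)}$.

Write $q=(x,y)\in\T^{2d}$ and $r=x-y\in[-\pi,\pi)^d$. For a real function $F(q,\omega)$, let $\|F\|_{2,p}$ be its norm in $L^2(\mu;L^p(\T^{2d}))$, and put $\|F\|=\|F\|_{2,2}$. We use the closed quadratic form
\[
\cD(F)=\epsilon^{-1}\sum_j\lambda_j\|\partial_jF\|^2+\kappa\|\nabla_qF\|^2 .
\]
The following lemma lets us discard unlikely velocity fields.

\begin{lemma}\label{lem.rare}
Let $\omega$ have law $\mu$, and let $E$ be any event on the same probability space with $\P(E)\le e^{-R}$. Then
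\[
\E\big[1_E\|F(\cdot,\omega)\|_{L^2}^2\big]\le CR^{-1}\big(\cD(F)+\|F\|^2\big).
\]
\end{lemma}
\begin{proof}
Let $g=F(q,\omega)$. The entropy inequality and the Gaussian logarithmic Sobolev inequality \cite{Gro} give
\[
R\,\E[1_Eg^2]\le\operatorname{Ent}(g^2)+\E g^2\,\log\E e^{R1_E}\le2\sum_j\E|\partial_jg|^2+(\log2)\,\E g^2 .
\]
Integrate in $q$ and use $\lambda_j\ge1$.
\end{proof}

\subsection{Specification of the two-point motion}

The two-point motion $Q_t=(X_t,Y_t)$ solves
\begin{equation}\label{eq.sde}
dQ_t=\big(u(t,X_t),u(t,Y_t)\big)\,dt+\sqrt{2\kappa}\,dB_t,
\end{equation}
where $B$ is a Brownian motion in $\R^{2d}$ independent of $u$. For any bounded measurable drift, \eqref{eq.sde} has a pathwise unique strong solution \cite{Ver}. We use two standard consequences. Particles with the same initial point and noise but different drifts agree until they reach the support of the difference of the drifts. Also, for continuous drifts, the solution depends continuously in probability on the initial point and on the drift in the uniform norm.

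Let $P_t$ be the Markov semigroup of $(Q_t,\omega_t)$. Unless stated otherwise, $Q_0$ is uniform and independent of $(\omega,B)$. The next proposition is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop.basic}
\begin{enumerate}
\item For any continuous divergence-free drift independent of $(Q_0,B)$, the point $Q_t$ is uniform and independent of the pair consisting of the drift and $B$.
\item $P_t$ preserves $dq\otimes\mu$ and is a contraction for $\|\cdot\|$ and $\|\cdot\|_{2,1}$. Its adjoint is $JP_tJ$, where $JF(q,\omega)=F(q,-\omega)$.
\item $\|P_tF\|^2+2\int_0^t\cD(P_sF)\,ds\le\|F\|^2$.
\end{enumerate}
\end{proposition}

We call $F_t=P_tF_0$ a \emph{normalized solution} if $\|F_0\|=1$, and we then write
\[
\dd=(1-\|F_2\|^2)^{1/2}\le 1 .
\]
For time-dependent functions we set $\tn{G}^2=\int_0^1\|G_t\|^2\,dt$. A normalized solution satisfies, for $\tau\le1$,
\begin{equation}\label{eq.two}
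\int_0^2\cD(F_t)\,dt\le\dd^2,\qquad
\int_0^1\E\big|F_t(Q_\tau,\omega_\tau)-F_{t+\tau}(Q_0,\omega_0)\big|^2\,dt\le\tau\dd^2 .
\end{equation}
Indeed, by the Markov property the second integrand equals $\|F_t\|^2-\|F_{t+\tau}\|^2$.

The only stability estimate we need for trajectories is the following elementary one.

\begin{lemma}\label{lem.ode}
Let $X,\tilde X$ be particles with drifts $w+v$ and $w$ on $[0,\tau]$, with the same initial point and noise. Suppose $[w_s]_{C^\beta}\le K$, $|v|\le A$, and $\vartheta:=KA^{-1}(\tau A)^\beta\le1/2$. Then
\[
\Big|X_\tau-\tilde X_\tau-\int_0^\tau v(s,X_s)\,ds\Big|\le2\vartheta\,\tau A .
\]
\end{lemma}
\begin{proof}
The quantity $M=\sup_s|X_s-\tilde X_s|$ satisfies $M\le\tau A+K\tau M^\beta$. If $M\ge\tau A$, the last term is at most $\vartheta M$. Hence $M\le2\tau A$, and the left side is at most $K\tau M^\beta\le2\vartheta\tau A$.
\end{proof}

\section{Anomalous diffusion for the Ornstein--Uhlenbeck model}\label{s.main}

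Let $\Pi_K$ be the projection onto frequencies of size at most $K$ in $q$, and set
\[
\zeta(q)=\sum_{i=1}^d(1-\cos r_i)\simeq|r|^2,\qquad A_\ell=\{q:\ell/2<|r|\le\ell\},\qquad\nu=\beta/4 .
\]
The theorem rests on the next two propositions, whose proofs are deferred to Sections~\ref{s.reg} and~\ref{s.escape}.

\begin{proposition}[Regularity away from the diagonal]\label{prop.reg}
Every normalized solution satisfies, for $1\le K\le N$,
\begin{equation}\label{eq.reg}
\tn{\Pi_K(\zeta\nabla_qF)}\le C\big(N^{1-\nu}\dd+KN^{-\nu}\big).
\end{equation}
Moreover, for some $p_0>2$,
\begin{equation}\label{eq.sob}
\int_0^1\Big(\|\zeta F_t\|^2_{L^2(\mu;H^{\nu/2})}+\|\zeta F_t\|_{2,p_0}^2\Big)dt\le C .
\end{equation}
\end{proposition}

\begin{proposition}[Escape from the diagonal]\label{prop.escape}
Every normalized solution satisfies $\tn{1_{A_\ell}F}\le C\ell^c$ for $\ell\in(0,1]$.
\end{proposition}

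By \eqref{eq.sob}, $\int_0^1\|1_{A_\ell}F_t\|_{2,p_0}^2\,dt\le C\ell^{-4}$. Interpolate this with Proposition~\ref{prop.escape} and sum over dyadic $\ell$. For $p>2$ close enough to $2$ we get
\begin{equation}\label{eq.gain}
\int_0^1\|P_tF\|_{2,p}^2\,dt\le C\|F\|^2 .
\end{equation}

\begin{proposition}[Energy decay]\label{prop.gap}
If $\iint F\,dq\,d\mu=0$, then $\|P_tF\|\le Ce^{-ct}\|F\|$.
\end{proposition}
\begin{proof}
On $\T^{2d}$ put $\|g\|_*=\|g\|_{L^p}+\|\zeta g\|_{H^{\nu/2}}$. A sequence bounded in this norm has a subsequence converging in measure, hence in $L^2$. We claim that for every $\delta>0$ there is $K$ such that
\begin{equation}\label{eq.ehr}
\Big\|g-\int g\Big\|_{L^2}\le\delta\|g\|_*+K\|\Pi_K(\zeta\nabla g)\|_{L^2}.
\end{equation}
Otherwise, counterexamples $g_K$ with $\|g_K\|_*=1$ have an $L^2$ limit point $g$ with $\|g-\int g\|_{L^2}\ge\delta$ and $\zeta\nabla g=0$. This is impossible, because the complement of the diagonal is connected.

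Let $F_t$ be a normalized solution of mean zero. The Gaussian Poincar\'e inequality gives $\|\int F_t\,dq\|^2\le\epsilon\cD(F_t)$. Combining this with \eqref{eq.two} and \eqref{eq.reg}--\eqref{eq.ehr}, we find for $N\ge K$ that
\[
(1-\dd^2)^{1/2}\le\tn{F}\le C\dd+C\delta+CK\big(N\dd+KN^{-\nu}\big).
\]
Choose $\delta$ small and then $N$ large, so that the right side is at most $\frac12+C\dd$. Then $\dd\ge c$, that is, $\|F_2\|^2\le1-c^2$. Now iterate.
\end{proof}

\begin{proposition}[Nash estimate]\label{prop.nash}
For $F\in L^2$ and $t>0$, we have $\|P_tF\|\le C(1+t^{-C})\|F\|_{2,1}$.
\end{proposition}
\begin{proof}
Assume $\|F\|_{2,1}=1$ and write $F_t=P_tF$, so that $\|F_t\|_{2,1}\le1$. By interpolation, $\|F_t\|\le\|F_t\|_{2,p}^\vartheta$ for some $\vartheta\in(0,1)$. For $t\le1$, monotonicity and \eqref{eq.gain} give
\[
t\|F_{2t}\|^{2/\vartheta}\le\int_t^{2t}\|F_s\|_{2,p}^2\,ds\le C\|F_t\|^2 .
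\]
Let $A=\vartheta/(2-2\vartheta)$. The finite quantity $M=\sup_{t\le2}t^A\|F_t\|$ then satisfies $M\le CM^\vartheta$, so $M\le C$. Larger times follow by contraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Since $P_t^*=JP_tJ$, Proposition~\ref{prop.nash} also holds for $P_t^*$. Write $P_t$ as a product of three copies of $P_{t/3}$. Use Proposition~\ref{prop.gap} for the middle one and Proposition~\ref{prop.nash} for the other two. For $G,G'\in L^2(\T^{2d})$ this gives
\begin{equation}\label{eq.kernel}
\Big|\langle G,P_tG'\rangle-\int G\int G'\Big|\le M_t\|G\|_{L^1}\|G'\|_{L^1},\qquad M_t=C(1+t^{-C})e^{-ct}.
\end{equation}
Equation \eqref{eq.ad} is the forward equation of $X$, and the two particles are conditionally independent given $u$ and $Q_0$. Hence, for mean-zero $g$,
\[
\E\langle S_t^\kappa g,g'\rangle^2=\langle g\otimes g,P_t(g'\otimes g')\rangle\le M_t\|g\|_{L^1}^2\|g'\|_{L^1}^2 .
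\]
Take $g=\varrho(\cdot-x)-1$ and $g'=\varrho(\cdot-x')$, where $\varrho$ is a smooth probability density, and integrate in $x,x'$. By Parseval's identity,
\[
\E\sum_{k\ne0}\sum_{k'}|\hat\varrho(k)|^2|\hat\varrho(k')|^2\big|\langle S^\kappa_te^{ik\cdot x},e^{ik'\cdot x}\rangle\big|^2\le4M_t .
\]
Letting $\varrho$ tend to a Dirac mass, Fatou's lemma gives \eqref{eq.hs}. The operator norm is at most $\min(1,\|S_t^\kappa\|_{\rm HS})$, so \eqref{eq.op} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.main}]
Part 1 follows from \eqref{eq.kernel} and continuity in the starting point.

For part 2, the field $-u(t-\cdot)$ has the law of $u$, so $S_t^\kappa$ and its adjoint have the same law. Start the pair at $X_0=Y_0$, uniformly distributed. The fluctuation--dissipation identity (cf.\ \cite{DE}) and translation invariance give
\[
\|\theta_0\|^2_{L^2}-\E\|(S^\kappa_t)^*\theta_0\|^2_{L^2}=\tfrac12\E|\theta_0(X_t)-\theta_0(Y_t)|^2=\sum_{k\neq0}|\hat\theta_0(k)|^2\,\E\big[1-\cos k\cdot(X_t-Y_t)\big].
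\]
By part 1 the angle $k\cdot(X_t-Y_t)$ has density at most $1+M_t$. Each of the last expectations is therefore at least $c(1+M_t)^{-2}$.

For part 3, the sum $\sum_{n\ge0}e^{cn}\|S^\kappa_n\|_{L^2\to L^2}^2$ has expectation bounded uniformly in $\kappa$ if $c$ is small. Apply Fatou's lemma along a sequence $\kappa\to0$, and use that the operator norm is nonincreasing in time.
\end{proof}

\section{Regularity away from the diagonal}\label{s.reg}

A small change of the velocity field barely changes $F$, but a short time later it has displaced the particles. Comparing the two effects controls a derivative of $F$ in $q$.

\begin{lemma}\label{lem.comm}
Fix a basis field $h=e_j$ and let $V(q)=(h(x),h(y))$. Every normalized solution satisfies, for $1\le K\le N$,
\[
\tn{\Pi_K(V\cdot\nabla_qF)}\le C_j\big(N^{1-\nu}\dd+KN^{-\nu}\big).
\]
\end{lemma}
\begin{proof}
Since $V$ is divergence-free,
\begin{equation}\label{eq.triv}
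\|\Pi_K(V\cdot\nabla g)\|_{L^2}\le CK\|g\|_{L^2}.
\end{equation}
We may therefore assume that $N$ is large. Set
\[
R=N^\nu,\quad a=N^{-2\nu},\quad\sigma=N^{-1+\nu},\quad\tau=\epsilon\sigma,\quad D=\epsilon^{1/2}\sigma a\le CN^{-1-\nu}.
\]
The process $\omega'_s=\omega_s+ae^{-\lambda_js/\epsilon}h$ is the Ornstein--Uhlenbeck process started at $\omega_0+ah$. Let $Q'$ be the corresponding two-point motion, with the same $Q_0$ and $B$. The event
\[
\cG=\Big\{\sup_{s\le\tau}\|\omega_s\|_{C^\beta}\le R,\ \sup_{s\le\tau}|B_s|\le R\sqrt\tau\Big\}
\]
fails with probability at most $e^{-cR^2}$. Write $G=F_t(\cdot,\omega_\tau)$.

\emph{Step 1: the values of $G$ at the two endpoints are close.} If $\|\omega\|_{C^\beta}\le R$, then $|Z_j|\le CR$. Since $aR\le1$, the formula for a shifted Gaussian density gives
\begin{equation}\label{eq.cm}
\int_{\|\omega\|_{C^\beta}\le R}\Psi(\omega+a'h)\,d\mu\le C\int\Psi\,d\mu\qquad(\Psi\ge0,\ 0\le a'\le a).
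\end{equation}
Consider the five quantities
\[
F_t(Q_\tau,\omega_\tau),\quad F_{t+\tau}(Q_0,\omega_0),\quad F_{t+\tau}(Q_0,\omega_0'),\quad F_t(Q'_\tau,\omega'_\tau),\quad F_t(Q'_\tau,\omega_\tau).
\]
We estimate their successive differences in $\int_0^1\E[1_\cG|\cdot|^2]\,dt$. The first is at most $\tau\dd^2$ by \eqref{eq.two}. The third is at most $C\tau\dd^2$: condition on $\omega_0$ and use \eqref{eq.cm} and \eqref{eq.two}. For the second and fourth, note that $Q_0$ and $Q'_\tau$ are each uniform and independent of $\omega$. Integrating $\partial_jF$ along the shift and using \eqref{eq.cm} bounds them by $Ca^2\epsilon\dd^2$. As $\sigma\le a^2$,
\begin{equation}\label{eq.close}
\int_0^1\E\big[1_\cG|G(Q_\tau)-G(Q_\tau')|^2\big]\,dt\le C\epsilon a^2\dd^2 .
\end{equation}

\emph{Step 2: the displacement.} On $\cG$, apply Lemma~\ref{lem.ode} to each particle, with H\"older constant $\epsilon^{-1/2}R$ and $A=C\epsilon^{-1/2}a$. Here $\vartheta\le CRa^{-1}D^\beta\le CN^{-\nu}$. During $[0,\tau]$ the point $Q'$ moves by at most $CR\sqrt\sigma\le CN^{-\nu}$, and $e^{-\lambda_js/\epsilon}=1+O(\sigma)$. Therefore
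\begin{equation}\label{eq.disp}
Q'_\tau-Q_\tau=D\big(V(Q'_\tau)+O(N^{-\nu})\big).
\end{equation}

\emph{Step 3: duality.} Fix $t$ and $(\omega,B)\in\cG$. Almost surely the maps $Q_0\mapsto Q_\tau$ and $Q_0\mapsto Q'_\tau$ preserve Lebesgue measure. So, for every $\psi$ with $\Pi_K\psi=\psi$,
\[
\int\big(G(Q_\tau)-G(Q'_\tau)\big)\psi(Q_\tau)\,dQ_0=\int G(Q'_\tau)\big(\psi(Q'_\tau)-\psi(Q_\tau)\big)\,dQ_0 .
\]
Expand the right side about $Q'_\tau$ using \eqref{eq.disp}. The Sobolev inequality on balls of radius $C/K$ shows that $q\mapsto\sup_{|q'-q|\le CD}|\nabla^2\psi(q')|$ has $L^2$ norm at most $CK^2\|\psi\|_{L^2}$. Since $DK\le CN^{-\nu}$, the right side equals
\[
D\int G\,V\cdot\nabla\psi\,dq+O\big(DKN^{-\nu}\|G\|_{L^2}\|\psi\|_{L^2}\big).
\]
Taking the supremum over $\psi$, we obtain on $\cG$
\[
\|\Pi_K(V\cdot\nabla G)\|_{L^2}\le D^{-1}\|G(Q_\tau)-G(Q'_\tau)\|_{L^2(dQ_0)}+CKN^{-\nu}\|G\|_{L^2}.
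\]
Square, take expectations, and integrate in $t$, using \eqref{eq.close} and $D^{-1}\epsilon^{1/2}a=N^{1-\nu}$. By \eqref{eq.triv} and Lemma~\ref{lem.rare}, the complement of $\cG$ contributes at most $CK^2R^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.reg}]
Let $\mathcal M$ be the set of complex vector fields on $\T^{2d}$ that obey the bound of Lemma~\ref{lem.comm}, with a constant depending on the field. It is a vector space. It is closed under multiplication by trigonometric polynomials, as one sees by increasing $K$ and $N$ by the degree.

For $k\neq0$ and $n\perp k$, it contains $V_{k,n}=e^{ik\cdot x}n\cdot\nabla_x+e^{ik\cdot y}n\cdot\nabla_y$, and hence
\[
e^{-ik\cdot x}\big(V_{k,n}-e^{-ik\cdot y}V_{2k,n}\big)=(1-e^{ik\cdot r})\,n\cdot\nabla_x .
\]
Put $p_l=1-e^{ir_l}$ and let $l\ne m$. Then $\mathcal M$ contains $p_m\partial_{x_l}$, $p_l\partial_{x_m}$ and $(p_l+p_m-p_lp_m)(\partial_{x_l}-\partial_{x_m})$. So it contains $p_l\partial_{x_l}-p_m\partial_{x_m}$, and after multiplication by $p_l$ also $p_l^2\partial_{x_l}$. Since $1-\cos r_l=-\frac12e^{-ir_l}p_l^2$, we get $\zeta\partial_{x_l}\in\mathcal M$. By symmetry $\zeta\partial_{y_l}\in\mathcal M$. This proves \eqref{eq.reg}.

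Taking $K=N$ gives $\tn{\Pi_N\nabla_q(\zeta F)}\le CN^{1-\nu}$. A dyadic sum and the Sobolev embedding give \eqref{eq.sob}.
\end{proof}

\section{Escape from the diagonal}\label{s.escape}

We now prove Proposition~\ref{prop.escape}. We may assume that $\ell$ is small. If $\kappa\ge\ell^{5/4}$, the embedding $H^1(\T^2)\subset L^8(\T^2)$ in the variables $(x_1,x_2)$ and \eqref{eq.two} give
\[
\tn{1_{A_\ell}F}^2\le C\ell^{3/2}(1+\kappa^{-1})\le C\ell^{1/4}.
\]
So we assume from now on that $\kappa\le\ell^{5/4}$.

Throughout the section $R=\ell^{-\gamma}$. The exponent $\gamma>0$ is chosen so small that each fixed positive power of $\ell$ below beats each of the finitely many powers of $R$ that occur. In expressions $R^C$, the exponent does not depend on $\gamma$.

\subsection{First case: refreshing}

Suppose $z>2\alpha$. Together with \eqref{eq.range}, this makes the numbers
\[
\gamma_0=\tfrac12\big(1-\alpha+\tfrac z2-\max(z,1)\big),\qquad\gamma_1=\min\big(\gamma_0/2,\ (1+\alpha)\beta-\alpha\big)
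\]
positive. Set $\sigma=\ell^{\max(z,1)+\gamma_0}$ and $\tau=\epsilon\sigma$. Split $\omega=w+v$, where $v$ consists of the modes with $(2\ell)^{-1}\le|k|\le\ell^{-1}$. The processes $w$ and $v$ are independent.

Let $\bar F$ be the average of $F$ over $v$. The Gaussian Poincar\'e inequality gives
\begin{equation}\label{eq.avg}
\|F-\bar F\|^2\le C\epsilon\ell^z\cD(F).
\end{equation}
Put $f=\bar F_{t+\tau}(Q_0,w_0)$ and $g=\bar F_t(Q_\tau,w_\tau)$. By \eqref{eq.two} and \eqref{eq.avg},
\begin{equation}\label{eq.fg}
\int_0^1\E|f-g|^2\,dt\le C\epsilon\ell^z .
\end{equation}

Choose a $2\pi$-periodic function $\chi$ with $\chi'\ge1/\ell$ on $[-\ell,\ell]$, $\chi'\ge-C$ everywhere, and $|\chi^{(n)}|\le C\ell^{-n}$ for $n\le2$. With $v_0^1$ the first component of $v_0$, define
\[
\phi(q)=\chi(r_1)\big(v_0^1(x)-v_0^1(y)\big),\qquad V(q)=(v_0(x),v_0(y)).
\]
By homogeneity, $\E[v_0\cdot\nabla v_0^1](x)$ does not depend on $x$. Hence
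\[
\E[V\cdot\nabla\phi](q)=2\chi'(r_1)\sum_{(2\ell)^{-1}\le|k|\le\ell^{-1}}|k|^{-d-2\alpha}\Big(1-\frac{k_1^2}{|k|^2}\Big)(1-\cos k\cdot r).
\]
The sum lies between $0$ and $C\ell^{2\alpha}$. On $A_\ell$ we have $1-\cos k\cdot r\ge(k\cdot r)^2/3$, and the mixed terms in $(k\cdot r)^2$ cancel by reflection symmetry. So the sum is at least $c\ell^{2\alpha}$ there, and
\begin{equation}\label{eq.pos}
\E[V\cdot\nabla\phi]\ge c\ell^{2\alpha-1}1_{A_\ell}-C\ell^{2\alpha}.
\end{equation}

Let $\cG$ be the event that $\|w_s\|_{C^\beta}\le R$ and $|B_s|\le R\sqrt\tau$ for $s\le\tau$. Let $\cG'$ be the event that, for $s\le\tau$ and $n\le2$,
\[
\|\nabla^nv_s\|_{L^\infty}\le R\ell^{\alpha-n},\qquad\|v_s-v_0\|_{L^\infty}\le R\ell^{\alpha+\gamma_0/2}.
\]
After division by the displayed powers of $\ell$, these Gaussian fields have bounded variance and expected supremum $O(|\log\ell|^{1/2})$. So $\cG$ and $\cG'$ each fail with probability at most $e^{-cR^2}$. In particular, \eqref{eq.pos} remains true with $1_{\cG'}$ inside the expectation.

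Let $\tilde Q$ be the two-point motion with drift $\epsilon^{-1/2}w$ and the same $Q_0,B$. On $E=\cG\cap\cG'$, both pairs move by at most $CR\ell^{1+\gamma_0/2}$ during $[0,\tau]$. Lemma~\ref{lem.ode} applies with $A=\epsilon^{-1/2}R\ell^\alpha$ and $\vartheta\le C\ell^{(1+\alpha)\beta-\alpha}$. It gives
\[
Q_\tau-\tilde Q_\tau=\epsilon^{1/2}\sigma\big(V(Q_0)+O(R^2\ell^{\alpha+\gamma_1})\big).
\]
Since $|\nabla^n\phi|\le CR\ell^{\alpha-n}$ on $E$, it follows that
\begin{equation}\label{eq.taylor}
\phi(Q_\tau)-\phi(\tilde Q_\tau)=\epsilon^{1/2}\sigma\big((V\cdot\nabla\phi)(Q_0)+O(R^3\ell^{2\alpha-1+\gamma_1})\big).
\end{equation}

The process $v$ is independent of $(Q_0,\tilde Q_\tau,w,B)$. By Proposition~\ref{prop.basic}, it is also independent of $(Q_\tau,w,B)$. As $\phi$ is odd in $v$ and $\cG'$ is even,
\[
\E[1_Ef^2\phi(\tilde Q_\tau)]=0=\E[1_Eg^2\phi(Q_\tau)].
\]
Therefore
\[
\E\big[1_Ef^2\big(\phi(Q_\tau)-\phi(\tilde Q_\tau)\big)\big]=\E\big[1_E(f^2-g^2)\phi(Q_\tau)\big]\le CR\ell^\alpha(\E|f-g|^2)^{1/2}.
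\]
Insert \eqref{eq.taylor} and \eqref{eq.pos}, integrate in $t$, and use \eqref{eq.fg}. This gives
\[
\int_0^1\E[1_\cG1_{A_\ell}(Q_0)f^2]\,dt\le CR^3\ell^{\gamma_1}+CR\ell^{1-\alpha+z/2}\sigma^{-1}=CR^3\ell^{\gamma_1}+CR\ell^{\gamma_0}.
\]
Removing $1_\cG$ costs $CR^{-2}$, by Lemma~\ref{lem.rare} and $\cD(\bar F)\le\cD(F)$. Replacing $\bar F$ by $F$ costs a factor $2$ and a term $C\ell^z$, and shifting time costs $\tau$. This proves Proposition~\ref{prop.escape} when $z>2\alpha$, uniformly in $\epsilon\le1$.

\subsection{Second case: sweeping}\label{ss.sweep}

Suppose now that $z\le2\alpha$. We use only that $z<1$ and $\alpha<1/2$. Constants may depend on $\epsilon$. Set $T=\ell^{(1-2\alpha)/2}$ and
\[
W(q,u)=1\{q\in A_\ell,\ |u(x)\wedge r|\ge\ell/R\},
\]
where $|u\wedge r|$ is the area of the parallelogram spanned by $u$ and $r$. When $W=1$, the particles are moving and neither is directly behind the other.

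\begin{proposition}[Occupation time]\label{prop.ld}
For small $\ell$, the event $\mathcal O=\{\int_0^TW(Q_s,u_s)\,ds\ge T/R\}$ has probability at most $e^{-2R}$.
\end{proposition}

We first show that this completes the proof of Proposition~\ref{prop.escape}. Fix $q\in A_\ell$ and a unit vector $n\perp r$. If $W=0$, then $|n\cdot u(x)|\le2/R$, and $n\cdot u(x)$ is a Gaussian variable with variance comparable to $1$. For a standard Gaussian $Z$, the one-dimensional Sobolev inequality gives
\[
\E[g(Z)^21_{|Z|\le\delta}]\le C\delta\,\E[g(Z)^2+g'(Z)^2].
\]
Apply this in the Gaussian coordinate proportional to $n\cdot u(x)$ and integrate over the other variables. We obtain
\begin{equation}\label{eq.align}
\tn{(1_{A_\ell}-W)F}^2\le C/R .
\end{equation}

Next put $W_s=W(Q_s,u_s)$. For fixed $t$, the process $M_s=F_{t+T-s}(Q_s,\omega_s)$, $s\le T$, is a martingale. By stationarity,
\[
\tn{WF}^2\le T+\int_0^1\frac1T\int_0^T\E[W_sM_s^2]\,ds\,dt .
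\]
On $\mathcal O^c$ we use $M_s^2\le2M_0^2+2|M_s-M_0|^2$. By \eqref{eq.two}, this event contributes at most $2/R+2T$.

To treat $\mathcal O$, let $E$ be the event that the conditional probability of $\mathcal O$, given the velocity path, exceeds $e^{-R}$. Then $\P(E)\le e^{-R}$, so $E$ contributes at most $C/R$ by Lemma~\ref{lem.rare}. On $E^c$, H\"older's inequality, applied conditionally on the velocity path, gives
\[
\E[1_{\mathcal O\setminus E}W_sM_s^2]\le C\ell^{-4}e^{-(1-2/p_0)R}\|\zeta F_{t+T-s}\|_{2,p_0}^2 .
\]
By \eqref{eq.sob}, used on $[0,1]$ and on $[1,2]$, this contributes at most $C\ell^{-4}e^{-cR}$. Together with \eqref{eq.align}, these bounds give $\tn{1_{A_\ell}F}\le C\ell^c$.

\subsection{Proof of the occupation time estimate}\label{ss.ld}

We use two further lengths, $b=R^{-3}\ell$ and $L=R^3\ell$. The eddies will have size $b$, and the pair will advance by $10L$ in each time step.

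\medskip
\emph{Step 1: localization.} Outside an event of probability $e^{-cR^2}$,
\begin{gather*}
\sup_{s\le1}\|u_s\|_{C^\beta}+\|u\|_{C^{\beta/3}([0,1]\times\T^d)}\le R,\\
\sqrt{2\kappa}\,|B_s-B_{s'}|\le R^{-13}b\quad\text{whenever }s,s'\le1,\ |s-s'|\le R^5\ell .
\end{gather*}
The second line uses $\kappa\le\ell^{5/4}$. Suppose these bounds hold and $\mathcal O$ occurs. Then $W_{s_*}=1$ for some $s_*\le T$, so $R^{-1}\le|u(s_*,X_{s_*})|\le R$. Choose $x_0$ nearest to $X_{s_*}$ in a fixed $T$-net of $\T^d$. Choose $U$ nearest to $u(s_*,X_{s_*})$ in a fixed $R^{-20}$-net of $\{R^{-1}\le|U|\le R\}$. Let $\cB$ and $\cB'$ be the balls about $x_0$ of radii $R^2T$ and $R^2T/2$. Then
\begin{equation}\label{eq.loc}
|u-U|\le2R^{-20}\ \text{ on }[0,2T]\times\cB,\qquad Q_s\in\cB'\times\cB'\ \text{ for }s\le2T .
\end{equation}

There are at most $\ell^{-C}$ pairs $(x_0,U)$. We fix one and take a union bound at the end. Use orthonormal coordinates $x=(x_1,x_\perp)$ centered at $x_0$, with first axis $e=U/|U|$. Set
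\[
\tau=10L/|U|\le10R^4\ell,\qquad t_i=i\tau,\qquad n=\lceil T/\tau\rceil .
\]
Let $\cG_i$ be the event that $\sqrt{2\kappa}\,|B_s-B_{t_i}|\le R^{-13}b$ on $[t_i,t_{i+1}]$. Consider any drift within $4R^{-20}$ of $U$ on $[0,2T]\times\cB$. On $\cG_i$, a particle located in $\cB'$ at time $t_i$ satisfies
\begin{equation}\label{eq.line}
X_s=X_{t_i}+(s-t_i)U+O(R^{-13}b),\qquad t_i\le s\le t_{i+1}.
\end{equation}
Under \eqref{eq.loc}, $W_s=1$ implies $|r_\perp|\ge\ell/(2R^2)=Rb/2$. Define
\[
\tilde W(q)=1\{|r|\le2\ell,\ |r_\perp|\ge Rb/4\}.
\]
By \eqref{eq.line}, $W_s=1$ for some $s\in[t_i,t_{i+1}]$ forces $\tilde W(Q_{t_i})=1$. The event under consideration is therefore contained in
\[
\mathcal O'=\bigcap_{i<n}\cG_i\ \cap\ \bigcap_{i\le n}\{Q_{t_i}\in\cB'\times\cB'\}\ \cap\ \Big\{\sum_{i<n}\tilde W(Q_{t_i})\ge\frac n{2R}\Big\}.
\]

\medskip
\emph{Step 2: independent eddies.} Fix a divergence-free $h\in C_c^\infty(\R^d;\R^d)$ such that
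\begin{equation}\label{eq.h}
\int_\R h(x+se)\,ds=e\qquad\text{for }|x_\perp|\le3d .
\end{equation}
For example, take $h=(\partial_{x_2}\Psi,-\partial_{x_1}\Psi,0,\dots,0)$ with $\Psi=\varphi_1(x_1)x_2\varphi_2(x_\perp)$, where $\int\varphi_1=1$ and $\varphi_2=1$ on $\{|x_\perp|\le4d\}$. Fix also $\chi\in C_c^\infty(\R)$ equal to $1$ on $[0,2]$. For $a\in b\Z^d\cap\cB$ and integers $0\le m\le2Tb^{-z}$, define the \emph{eddy}
\[
h_{a,m}(t,x)=c_0\,b^\alpha\,\chi(b^{-z}t-m)\,h\Big(\frac{x-a}b\Big).
\]
The squared Cameron--Martin norm for $u$ of a mean-zero divergence-free field $g$ is comparable to
\[
\int_\R\Big(\|g\|_{\dot H^{(d+2\alpha+z)/2}}^2+\|\partial_tg\|_{\dot H^{(d+2\alpha-z)/2}}^2\Big)dt .
\]
The eddies have mean zero and their supports have bounded overlap. So $g=\sum s_{a,m}h_{a,m}$ satisfies
\[
\int_\R\|\partial_t^jg\|_{\dot H^k}^2\,dt\le C_kc_0^2\,b^{2\alpha+d+z-2jz-2k}\sum s_{a,m}^2\qquad(j=0,1)
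\]
for integers $k\ge0$, and by interpolation for real $k\ge0$. Hence, for a small constant $c_0>0$, the Cameron--Martin Gram matrix $\Gamma$ of the eddies satisfies $\Gamma\le I$.

Let $\xi'$ be the vector of Wiener integrals of the eddies. It has covariance $\Gamma$, and $\E[\xi'_{a,m}u]=h_{a,m}$. Let $\xi''$ be an independent standard Gaussian vector, and put $\xi=\xi'+(I-\Gamma)^{1/2}\xi''$. Then $\xi$ is a standard Gaussian vector, and in the decomposition
\[
u=w+\sum_{a,m}\xi_{a,m}h_{a,m}
\]
the divergence-free field $w$ is uncorrelated with $\xi$, hence independent of it.

Outside an event of probability $\ell^{-C}e^{-R^2/2}$, all $|\xi_{a,m}|\le R$. For any such amplitudes the sum of eddies has supremum at most $CRb^\alpha\le R^{-20}$ and $C^\beta$ norm at most $CRb^{\alpha-\beta}\le1$. We condition on $w$ and on the bounds $|\xi_{a,m}|\le R$. It then suffices to prove
\begin{equation}\label{eq.goal}
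\P(\mathcal O')\le e^{-R^2}
\end{equation}
in the following setting, which we keep for the rest of the proof.
\begin{itemize}
\item The field $w$ is deterministic, with $\sup_{s\le2T}\|w_s\|_{C^\beta}\le2R$ and $|w-U|\le3R^{-20}$ on $[0,2T]\times\cB$.
\item The law $\pi$ of $\xi$ is a product of standard Gaussians conditioned to lie in $[-R,R]$.
\end{itemize}
Then \eqref{eq.line} holds for every value of $\xi$. By Proposition~\ref{prop.basic}, each $Q_{t_i}$ is uniform and independent of $(\xi,B)$. Norms and integrals below refer to $dq\otimes\pi$.

\medskip
\emph{Step 3: an inequality for one time step.} An eddy with center $a$ is \emph{behind} $q\in\cB\times\cB$ if $a_1<\min(x_1,y_1)-\ell$. It is \emph{ahead} of $q$ if $a_1>\max(x_1,y_1)+\ell$. We call $f(q,\xi)$ \emph{local} if it vanishes for $q\notin\cB'\times\cB'$ and, for each $q$, does not depend on the amplitudes of the eddies behind or ahead of $q$.

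Fix $i<n$ and write $Q^-=Q_{t_i}$ and $Q^+=Q_{t_{i+1}}$. We claim that all local $f,g\in L^2$ satisfy
\begin{equation}\label{eq.step}
\int\tilde Wf^2\le R^{-2}\|f\|^2+\Lambda\delta^2,\qquad\text{where}\quad\delta^2=\E|f(Q^-,\xi)-g(Q^+,\xi)|^2,\quad\Lambda=R^C\ell^{-2\alpha}.
\end{equation}
Inside expectations we abbreviate $f=f(Q^-,\xi)$ and $g=g(Q^+,\xi)$.

Since $z<1$, we have $\tau\le b^z$. So for $m=\lfloor t_ib^{-z}\rfloor$ the time cutoff of $h_{a,m}$ equals $1$ throughout the step. Write $\xi_a=\xi_{a,m}$. Let $Q^a$ be the position at time $t_{i+1}$ of the pair that starts from $Q^-$ at time $t_i$, with the same noise but with $\xi_a$ replaced by $0$.

Choose a smooth $\Theta$ supported in $[-L,L]$ such that
\[
\Theta'=1\text{ on }[-3\ell,3\ell],\qquad\Theta'\ge-CR^{-3},\qquad|\Theta^{(k)}|\le C\ell^{1-k}\quad(k\le2).
\]
Choose a smooth $\psi:\R^{d-1}\to[0,1]$ equal to $1$ on $\{|x_\perp|\le d\}$ and supported in $\{|x_\perp|\le2d\}$. Set
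\[
D_a=\{y:\ 5L\le y_1-a_1<5L+b,\ |y_\perp-a_\perp|\ge Rb/8\}.
\]
For $q\in\cB\times\cB$ define
\[
\phi_a(q)=\Theta(r_1)\,\psi\Big(\frac{x_\perp-a_\perp}b\Big)1_{D_a}(y),\qquad\Phi(q,\xi)=\sum_a\xi_a\phi_a(q),
\]
and extend both by zero. The function $\phi_a$ vanishes outside
\[
\Sigma_a=\{|r_1|\le L,\ |x_\perp-a_\perp|\le2db,\ y\in D_a\}.
\]
These sets have bounded overlap, so $|\Phi|\le CR\ell$. If $q\in\Sigma_a$, the eddy at $a$ is behind $q$. Since $g$ is local and $\xi$ is independent of $(Q^+,B)$,
\begin{equation}\label{eq.zero}
\E[1_{\cG_i}g^2\Phi(Q^+,\xi)]=0 .
\end{equation}

We now bound from below the same expression with $f$ in place of $g$. Work on the event $\cG_i\cap\{Q^-\in\cB'\times\cB'\}$. Call $a$ \emph{relevant} if $Q^+$ or $Q^a$ lies in $\Sigma_a$. By \eqref{eq.line} there are at most $C$ relevant centers, and each has the following properties.
\begin{enumerate}
\item[(i)] The eddy at $a$ is ahead of $Q^-$. Indeed, $\max(X_1^-,Y_1^-)\le a_1-3L$.
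\item[(ii)] The second particle stays at transverse distance at least $Rb/9$ from $a$. It misses the eddy, so $Y^+=Y^a$.
\item[(iii)] The first particle crosses the eddy completely, and $|X^-_\perp-a_\perp|\le3db$.
\end{enumerate}
Let $D=c_0b^{1+\alpha}/|U|\ge R^{-C}\ell^{1+\alpha}$. By (iii) and \eqref{eq.h}, the time integral of $h_{a,m}$ along the straight line in \eqref{eq.line} equals $De$. Along the true path the integrand differs by $O(R^{-13}b^\alpha)$, on a set of times of length $O(b/|U|)$. Lemma~\ref{lem.ode}, with $K=CR$ and $A=CRb^\alpha$, adds an error at most $R^C\ell^{1+(1+\alpha)\beta}\le R^{-12}D$. Thus
\[
X^+-X^a=D\big(\xi_ae+O(R^{-12})\big).
\]
We have $|\nabla_x\phi_a|\le CR^3$ and $|\nabla_x^2\phi_a|\le CR^6/\ell$. Using (ii), we conclude that for relevant $a$
\begin{equation}\label{eq.kick}
\phi_a(Q^+)=\phi_a(Q^a)+D\big(\xi_a\,\partial_{x_1}\phi_a(Q^a)+O(R^{-9})\big).
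\end{equation}
For all other $a$, the three quantities $\phi_a(Q^+)$, $\phi_a(Q^a)$ and $\partial_{x_1}\phi_a(Q^a)$ vanish. We also have
\begin{equation}\label{eq.cover}
\sum_a\partial_{x_1}\phi_a(Q^a)\ge\tilde W(Q^-)-CR^{-3}.
\end{equation}
Indeed, at most $C$ terms are nonzero and each is at least $-CR^{-3}$. If $\tilde W(Q^-)=1$, choose $a_1$ with $5L\le Y_1^+-a_1<5L+b$, and choose $a_\perp$ nearest to $X_\perp^-$. Then $Q^+\in\Sigma_a$, and (ii) and \eqref{eq.line} show that the corresponding term equals $1$.

The point $Q^a$ is a function of $Q^-$, the noise, and the amplitudes other than $\xi_a$. By (i) and the locality of $f$, the same is true of $1_{\cG_i}f^2\phi_a(Q^a)$ and $1_{\cG_i}f^2\partial_{x_1}\phi_a(Q^a)$. Hence both are independent of $\xi_a$. The $\xi_a$ are centered, with a common variance in $[\frac12,1]$, and $\P(\cG_i)\ge\frac12$. Multiply \eqref{eq.kick} by $1_{\cG_i}f^2\xi_a$, sum over $a$, take expectations, and use \eqref{eq.cover}. This gives
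\[
\E[1_{\cG_i}f^2\Phi(Q^+,\xi)]\ge D\Big(\frac14\int\tilde Wf^2-CR^{-3}\|f\|^2\Big).
\]
By \eqref{eq.zero}, the left side is at most $CR\ell\,\E|f^2-g^2|\le CR\ell\,\delta(2\|f\|+\delta)$. Since $\ell/D\le R^C\ell^{-\alpha}$, Young's inequality gives \eqref{eq.step}.

\medskip
\emph{Step 4: iteration.} We finish with a Feynman--Kac argument. Put $\lambda=1/(2\Lambda)$ and
\[
H_i=\prod_{j<i}\Big(e^{\lambda\tilde W(Q_{t_j})}1_{\cG_j}\Big)\prod_{j\le i}1\{Q_{t_j}\in\cB'\times\cB'\},\qquad\rho_i(Q_{t_i},\xi)=\E[H_i\mid Q_{t_i},\xi].
\]
The function $\rho_i(q,\cdot)$ does not depend on the eddies ahead of $q$. To see this, fix a level $l$ and change only amplitudes with $a_1>l+\ell$. By \eqref{eq.line}, a path with $H_i\ne0$ that ends in $\{\max(x_1,y_1)\le l\}$ has kept both first coordinates below $l+b$. It has not met the altered eddies, whose radius is $O(b)$, so it is the same path for both choices of amplitudes. The two functions $\rho_i$ therefore agree almost everywhere on $\{\max(x_1,y_1)\le l\}$.

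Let $f_i(q,\cdot)$ be the average of $\rho_i(q,\cdot)$ over the eddies behind $q$. Then $f_i$ is local and nonnegative, and $\int f_i=\E H_i$. Take $f=e^{\lambda\tilde W}f_i$ and $g=f_{i+1}$. By the Markov property for fixed $\xi$,
\[
\|g\|^2=\E[H_{i+1}g(Q^+,\xi)]=\E\big[\rho_i(Q^-,\xi)e^{\lambda\tilde W(Q^-)}1_{\cG_i}g(Q^+,\xi)\big].
\]
On $\cG_i$, the eddies behind $Q^-$ are not met during the step, and they are still behind $Q^+$. So, given $Q^-$, the factor $1_{\cG_i}g(Q^+,\xi)$ does not depend on them, and we may replace $\rho_i$ by $f_i$. Hence $\|g\|^2\le\E[fg]$, which gives $\delta^2\le\|f\|^2-\|g\|^2$. Now \eqref{eq.step} yields
\[
\|f_i\|^2\ge\|f\|^2-2\lambda\int\tilde Wf^2\ge\|g\|^2-2\lambda R^{-2}\|f\|^2 .
\]
As $\|f\|^2\le2\|f_i\|^2$, we obtain $\|f_{i+1}\|^2\le(1+4\lambda R^{-2})\|f_i\|^2$. Therefore $\E H_n\le\|f_n\|\le\exp(2\lambda nR^{-2})$.

On $\mathcal O'$ we have $H_n\ge\exp(\lambda n/(2R))$, so
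\[
\P(\mathcal O')\le\exp\Big(-\frac{\lambda n}{4R}\Big),\qquad\lambda n\ge R^{-C}\ell^{2\alpha-1}T=R^{-C}\ell^{-(1-2\alpha)/2}.
\]
Because $\alpha<1/2$, this proves \eqref{eq.goal}. The union bound over $(x_0,U)$ gives $\P(\mathcal O)\le\ell^{-C}e^{-cR^2}\le e^{-2R}$, which is Proposition~\ref{prop.ld}. \qed

\appendix
\section{Properties of the two-point motion}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop.basic}]
For part 1, condition on the drift. If it is smooth, then \eqref{eq.sde} generates a volume-preserving flow for each Brownian path. So $Q_t$ is uniform and independent of $B$. This property passes to limits in probability, and mollifying the drift gives the general case.

It follows that $dq\otimes\mu$ is invariant and that
\[
\|P_tF(\cdot,\omega)\|_{L^p}\le\E\big[\|F(\cdot,\omega_t)\|_{L^p}\,\big|\,\omega_0=\omega\big]\qquad(p=1,2).
\]
Jensen's inequality gives both contraction properties.

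For the remaining claims, replace the drift by
\[
u^n=\epsilon^{-1/2}\sum_{j\le n}|k_j|^{-d/2-\alpha}\,T_n(Z_j)\,e_j ,
\]
where $T_n\in C_c^\infty(\R)$ is odd and equals the identity on $[-n,n]$. Then $u^n\to u$ in probability, uniformly on $[0,t]\times\T^d$. The process $(Q,Z_1,\dots,Z_n)$ is now a finite-dimensional diffusion with generator
\[
\epsilon^{-1}\sum_{j\le n}\lambda_j(\partial_j^2-Z_j\partial_j)+\kappa\Delta_q+\big(u^n(x)\cdot\nabla_x+u^n(y)\cdot\nabla_y\big).
\]
Its semigroup $P_t^n$ preserves bounded smooth functions with bounded derivatives. The first two terms of the generator are symmetric, with Dirichlet form $\cD$. The last is antisymmetric and changes sign under $J$. Integration by parts gives $(P_t^n)^*=JP_t^nJ$, and part 3 for $P^n_t$ with equality.

If $F$ is such a smooth function of finitely many coordinates, then $P_t^nF\to P_tF$ in $L^2$, by continuity in the drift. The adjoint formula passes to the limit. So does the inequality in part 3, by Fatou's lemma and the lower semicontinuity of $\cD$. Both extend to all $F\in L^2$ by density.
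\end{proof}

\end{document}
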